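\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\MM}{\mathbf{MM}}
\newcommand{\DM}{\mathbf{DM}_{\mathrm{gm}}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
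\numberwithin{equation}{section}

\begin{document}

\title{Mixed motives as cohomology groups of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that every Nori motive over a subfield of $\C$ is isomorphic, up to a Tate twist, to a full cohomology group of an affine variety whose reduced cohomology lies in two consecutive degrees. We then show that one may use instead a smooth affine cubic hypersurface, or a projective variety. We also realize every morphism and every extension of motives in the cohomology of a triple of varieties. Motives were previously known to be quotients and subobjects of twisted cohomology groups, by a theorem of Fres\'an and Jossen.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
This paper concerns the realization problem for mixed motives: which motives occur as the cohomology of an algebraic variety? Let $k$ be a subfield of $\C$, and let $\MM(k)$ be Nori's category of mixed motives over $k$ with rational coefficients \cite{HM17}. A variety $X$ over $k$, a closed subvariety $Y\subset X$ and two integers $n,r$ give an object
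\begin{equation}\label{eq:elementary}
H^n(X,Y)(r)
\end{equation}
of $\MM(k)$. By construction, a general object is only a \emph{subquotient} of one of these. Subquotients are there to make the category abelian, and they need not come with any visible geometry. For instance, a pure motive may be cut out of the cohomology of a smooth projective variety by a projector that is motivated in the sense of Andr\'e \cite{An96} but is not known to be algebraic. The problem is to decide whether subquotients really produce anything new, that is, whether every motive is isomorphic to one of the form \eqref{eq:elementary}.

The question arises from two directions. On the foundational side, there is a functor from Voevodsky's category $\DM(k)$ to the bounded derived category of $\MM(k)$, which is conjectured to be an anti-equivalence. This conjecture predicts that every object of $\MM(k)$ is at least a cohomology object of a Voevodsky motive. On the side of periods, one would like to have a variety whose cohomology carries a given set of periods and no others. Brown \cite[\S 1.4]{Br16} and Dupont \cite[\S 1.2]{Du18} explain the Diophantine interest of such constructions, and their difficulty already for mixed Tate motives.

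To our knowledge, the best general result so far is due to Fres\'an and Jossen \cite{FJ18}. They prove that every motive is a quotient of a motive of the form \eqref{eq:elementary}, and dually, that every motive is a subobject of one. In this paper we solve the realization problem in full. It turns out that even the subvariety $Y$ is unnecessary.

\begin{thm}\label{thm:main}
Let $M$ be an object of $\MM(k)$. There exist an affine variety $W$ over $k$ and integers $n\geq 1$ and $r$ such that
\[
M\ \simeq\ H^n(W)(r),
\]
and such that the reduced cohomology of $W$ vanishes outside degrees $n$ and $n+1$.
\end{thm}

Our variety $W$ is singular and reducible. If one gives up control of the other degrees, the variety can be taken to be of a very special kind.

\begin{thm}\label{thm:smooth}
Let $M$ be an object of $\MM(k)$. Each of the following classes contains a variety $V$ over $k$ such that $M\simeq H^n(V)(r)$ for some integers $n$ and $r$:
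\begin{enumerate}[label=$(\alph*)$]
\item Zariski open subsets of affine spaces;
\item smooth cubic hypersurfaces in affine spaces;
\item projective varieties.
\end{enumerate}
\end{thm}

Morphisms and extensions of motives can be realized as well.

\begin{thm}\label{thm:sequences}
Let $0\to M'\to M\to M''$ be an exact sequence in $\MM(k)$. There exist an affine variety $X$ over $k$, closed subvarieties $Z\subset Y\subset X$ and integers $n,r$ such that the given sequence is isomorphic to
\[
0\to H^n(X,Y)(r)\to H^n(X,Z)(r)\to H^n(Y,Z)(r).
\]
\end{thm}

All three theorems are unconditional. Here are some consequences.

\begin{cor}\label{cor}\
\begin{enumerate}[label=$(\alph*)$]
\item The functor $H^0\colon \DM(k)^{\mathrm{op}}\to\MM(k)$ is essentially surjective.
\item Let $H$ be a rational Hodge structure in the Tannakian category generated by the cohomology of complex abelian varieties. For example, $H$ may be any polarizable Hodge structure of K3 type, of any rank. Then $H$ is isomorphic, up to a Tate twist, to a full cohomology group of a smooth affine cubic hypersurface over $\C$.
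\item Let $M$ be an object of $\MM(k)$, and let $p_1,\ldots,p_d$ be the pairings of a basis of its de Rham realization with a fixed element of the dual of its Betti realization. There exist a smooth affine variety $V$ over $k$, integers $n,r$ and a rational $n$-cycle $\Gamma$ on $V(\C)$ such that the integrals over $\Gamma$ of the closed algebraic $n$-forms on $V$ make up exactly the space $(2\pi i)^r(kp_1+\cdots+kp_d)$.
\end{enumerate}
\end{cor}

The Tate twist cannot be omitted, as the example $M=\Q(1)$ shows. The varieties that we construct have very large dimension and depend on a presentation of $M$, so we make no claim that they are useful for Diophantine estimates.

\subsection{Contents of the paper}
Our starting point is that the kernel of a pull-back map is a relative cohomology group, provided that the two pairs involved have cohomology in a single degree: one takes a mapping cone. The task is to bring an arbitrary subquotient into this form.

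Section \ref{sec:setting} lists the properties of Nori motives that we use. In \S\ref{sec:geometric} we single out a class of \emph{geometric} morphisms between the motives of pairs with cohomology in a single degree. The class is closed under linear combinations and tensor products, and each of its members has a mapping cone. The constructions are algebraic versions of standard ones in homotopy theory. The idea of bringing the cogroup structure of a suspension to bear on Nori motives is due to Fres\'an and Jossen, and \S\ref{sec:geometric} and Lemma \ref{lem:E} should be regarded as a variant of the method of \cite{FJ18}.

Section \ref{sec:kernels} contains the main step, Proposition \ref{prop:det}. It says that the image of a geometric kernel under a geometric morphism becomes a geometric kernel after it is tensored with the square of a determinant. The determinant is cut out by the action of a symmetric group on a power of a pair, and its square is a Tate motive. The linear algebra behind this is the familiar recovery of a subspace from its top exterior power, as in Chevalley's theorem on algebraic subgroups. Related arguments belong to the theory of observable subgroups \cite{BHM} and of abelian envelopes of tensor categories (\cite{OS}, \cite{CEOP}).

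Sections \ref{sec:I}--\ref{sec:III} prove the theorems. Two applications of Proposition \ref{prop:det} give Theorem \ref{thm:main} in \S\ref{sec:I}. In \S\ref{sec:II} we run the same argument on the graph of a morphism to get Theorem \ref{thm:sequences}. Finally, in \S\ref{sec:III} we use a family of affine quadrics to remove the singularities, and deduce Theorem \ref{thm:smooth} and Corollary \ref{cor}.

\section{Nori motives and notation}\label{sec:setting}

A \emph{variety} is a reduced quasi-projective scheme over $k$. Unions, intersections and preimages of closed subvarieties carry the reduced structure. A \emph{pair} $\cX=(X,Y)$ consists of a variety $X$ and a closed subvariety $Y$, possibly empty. The pair is \emph{affine} if $X$ is affine. Disjoint unions of pairs are formed termwise, and
\[
(X,Y)\times(X',Y'):=(X\times X',\ X\times Y'\cup Y\times X').
\]
Cohomology always has rational coefficients. A morphism of pairs is an \emph{equivalence} if it induces an isomorphism on singular cohomology in every degree. We use excision in the following form \cite[\S 2.1]{HM17}: if $f\colon X'\to X$ is proper and is an isomorphism over $X\setminus Y$, then $(X',f^{-1}(Y))\to(X,Y)$ is an equivalence. We call an affine pair \emph{$n$-good} if its cohomology vanishes outside degree $n$.

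We need the following known properties of $\MM(k)$.

\begin{enumerate}[label=(\arabic*)]
\item $\MM(k)$ is a neutral Tannakian category over $\Q$, with the Betti realization as a fibre functor \cite[Chapter 9]{HM17}. We use the same symbol for a motive and its Betti realization. A morphism is determined by the underlying linear map, and is invertible if that map is bijective. A submotive is determined by the underlying subspace.

\item Every pair $\cX$ has motives $H^n(\cX)$ that realize to its singular cohomology. Pull-back maps, the connecting maps of triples and the K\"unneth isomorphisms are morphisms of motives (\cite[Chapter 9]{HM17}; see also \cite[Chapter 4]{FJ}). We have $H^0(\Spec k)=\Q(0)$ and $H^1(\mathbb G_m,\{1\})=\Q(-1)$.

\item Consider a finite quiver in which each vertex $v$ carries an $n_v$-good pair $\cX_v$. Put $P_v=H^{n_v}(\cX_v)$, and suppose that each edge $v\to w$ carries a map $\alpha\colon P_v\to P_w$ that is either a pull-back map or the connecting map of a triple. Let
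\begin{equation}\label{eq:E}
E=\Big\{(e_v)\in\bigoplus_v\End_\Q(P_v)\ :\ \alpha e_v=e_w\alpha\text{ for every edge }\alpha\colon P_v\to P_w\Big\}.
\end{equation}
There is an exact functor from finite-dimensional left $E$-modules to $\MM(k)$ that preserves underlying vector spaces and sends the module $P_v$ to the motive $H^{n_v}(\cX_v)$. Every object and every morphism of $\MM(k)$ is, after a Tate twist, isomorphic to one in the image of such a functor. This is Nori's construction of $\MM(k)$, combined with his theorem that very good pairs suffice (\cite[\S 7.1, \S 9.1 and Theorem 9.2.22]{HM17}). Finitely many edges are enough because $\bigoplus_v\End_\Q(P_v)$ is finite-dimensional.

\item If $L$ is a motive of dimension $1$, then $L\otimes L\simeq\Q(-w)$ for some $w\in\Z$. Indeed, $L$ is simple and hence pure. By Arapura's identification of pure Nori motives with Andr\'e motives (\cite{Ar13}, \cite[Theorem 10.2.7]{HM17}), it is a direct summand of some $H^j(Z)(m)$ with $Z$ smooth and projective. The polarization of $H^j(Z)$ attached to an ample class is a morphism of motives \cite[\S 3]{An96}. By the Hodge--Riemann relations its restriction to $L$ is nonzero, which gives the isomorphism.

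\item There is a contravariant triangulated tensor functor $\DM(k)\to D^b(\MM(k))$ that sends the motive of a smooth variety $X$ to a complex with cohomology objects $H^n(X)$ (\cite[Theorem 7.4.17]{Ha16}, \cite[\S 10.1]{HM17}). Here $\DM(k)$ is the category of \cite{Vo00} with rational coefficients. For $X$ smooth and $Z\subset X$ smooth and closed of pure codimension $c$, there is a Gysin exact sequence of motives
\[
H^j(X)\to H^j(X\setminus Z)\to H^{j+1-2c}(Z)(-c)\to H^{j+1}(X).
\]
If $(Z,Z')$ is a pair with $Z$ projective and $U=Z\setminus Z'$ smooth of pure dimension $e$, then Poincar\'e duality gives an isomorphism of motives $H^{2e-j}(Z,Z')\simeq H^j(U)^\vee(-e)$. For these two statements see \cite[Chapter 4]{FJ}.
\end{enumerate}

Property (5) is used only in \S\ref{sec:III}.

\section{Construction of geometric morphisms}\label{sec:geometric}

In this section we construct a supply of morphisms of motives that have mapping cones among affine pairs. All pairs in \S\ref{sec:geometric}--\S\ref{sec:II} are affine.

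\subsection{Cylinders and gluing}
A morphism $\cX'=(X',Y')\to\cX=(X,Y)$ is an \emph{embedding} if $X'\to X$ is a closed immersion and $X'\cap Y=Y'$. In that case we put
\[
\cX/\cX':=(X,X'\cup Y).
\]
By excision, $H^j(X'\cup Y,Y)\simeq H^j(\cX')$. The sequence of the triple $Y\subset X'\cup Y\subset X$ therefore becomes an exact sequence of motives
\begin{equation}\label{eq:les}
\cdots\to H^{j-1}(\cX')\to H^j(\cX/\cX')\to H^j(\cX)\to H^j(\cX')\to\cdots.
\end{equation}

\begin{lem}\label{lem:cylinder}
Every morphism $f\colon\cX'\to\cX$ of affine pairs factors as
\[
\cX'\xrightarrow{\ i\ }\widetilde\cX\xrightarrow{\ p\ }\cX,
\]
where $\widetilde\cX$ is affine, $i$ is an embedding, and $p$ is an equivalence that has a section.
\end{lem}

\begin{proof}
Choose a closed immersion $u\colon X'\to\A^a$ and a morphism $h\colon X'\to\A^b$ with $h^{-1}(0)=Y'$. Put
\[
\widetilde\cX=(X\times\A^a\times\A^b,\ Y\times\A^a\times\{0\}),\qquad i=(f,u,h),
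\]
and let $p$ be the projection. The preimage under $i$ of the second member of $\widetilde\cX$ is $f^{-1}(Y)\cap Y'=Y'$, so $i$ is an embedding. The map $p$ is a homotopy equivalence on both members of the pair, and $x\mapsto(x,0,0)$ is a section.
\end{proof}

\begin{lem}\label{lem:gluing}
Let $s\colon\cW\to\cX_1$ be an equivalence and $g\colon\cW\to\cX_2$ a morphism of affine pairs. There exist an affine pair $\cZ$, a morphism $g'\colon\cX_1\to\cZ$ and an equivalence $s'\colon\cX_2\to\cZ$ such that $s^*g'^*=g^*s'^*$.
\end{lem}

\begin{proof}
Use Lemma \ref{lem:cylinder} to write $s=p_1i_1$ and $g=p_2i_2$, with embeddings $i_\nu\colon\cW\to\widetilde\cX_\nu=(\widetilde X_\nu,\widetilde Y_\nu)$. Let $z_\nu$ be a section of $p_\nu$, so that $z_\nu^*=(p_\nu^*)^{-1}$. Let $W$ be the first member of $\cW$, and put
\[
Z=\Spec\big(\mathcal O(\widetilde X_1)\times_{\mathcal O(W)}\mathcal O(\widetilde X_2)\big).
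\]
The ring $\mathcal O(\widetilde X_1)\times\mathcal O(\widetilde X_2)$ is generated as a module over its subring $\mathcal O(Z)$ by $(1,0)$ and $(0,1)$. Hence $\mathcal O(Z)$ is reduced and, by the Artin--Tate lemma, of finite type over $k$. The affine variety $Z$ is the union of $\widetilde X_1$ and $\widetilde X_2$, which meet along $W$.

Let $\cZ=(Z,\widetilde Y_1\cup\widetilde Y_2)$. Since $W\cap\widetilde Y_1=W\cap\widetilde Y_2$, the inclusions $a_\nu\colon\widetilde\cX_\nu\to\cZ$ are embeddings. They satisfy $a_1i_1=a_2i_2$. By excision,
\[
H^*(\cZ/\widetilde\cX_2)\simeq H^*(\widetilde\cX_1/\cW).
\]
The right side vanishes by \eqref{eq:les}, because $i_1$ is an equivalence. So $a_2$ is an equivalence. Take $g'=a_1z_1$ and $s'=a_2z_2$. Then $s^*g'^*=i_1^*a_1^*=i_2^*a_2^*=g^*s'^*$.
\end{proof}

A \emph{chain} from $\cX'$ to $\cX$ is a sequence of affine pairs $\cX'=\cX_0,\cX_1,\ldots,\cX_l=\cX$, together with, for each $\nu<l$, either a morphism $\cX_\nu\to\cX_{\nu+1}$ or an equivalence $\cX_{\nu+1}\to\cX_\nu$. By composing pull-back maps and their inverses, a chain induces morphisms of motives $H^j(\cX)\to H^j(\cX')$.

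\begin{lem}\label{lem:straighten}
Given a chain from $\cX'$ to $\cX$, there exist an affine pair $\cZ$ and an embedding
\[
f\sqcup s\colon\cX'\sqcup\cX\to\cZ
\]
such that $s$ is an equivalence and the chain induces $f^*(s^*)^{-1}$.
\end{lem}

\begin{proof}
We first find $f$ and $s$ without asking for an embedding, by induction on $l$. The case $l=0$ is trivial. Suppose that $f\colon\cX_0\to\cZ$ and $s\colon\cX_{l-1}\to\cZ$ work for the chain that ends at $\cX_{l-1}$. If the last arrow is an equivalence $\cX_l\to\cX_{l-1}$, compose it with $s$. If it is a morphism $g\colon\cX_{l-1}\to\cX_l$, apply Lemma \ref{lem:gluing} to $s$ and $g$. Then $(s^*)^{-1}g^*=g'^*(s'^*)^{-1}$, so $g'f$ and $s'$ work for the whole chain.

Now apply Lemma \ref{lem:cylinder} to $f\sqcup s$. This replaces $f\sqcup s$ by an embedding. The new $s$ is still an equivalence, and $f^*(s^*)^{-1}$ is unchanged.
\end{proof}

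\subsection{Good objects and geometric morphisms}
Let $\Sigma=(\A^1,\{0,1\})$. This pair is $1$-good, and evaluation on the segment $[0,1]$ identifies the motive $H^1(\Sigma)$ with $\Q(0)$.

A \emph{good object} is a motive $P=H^n(\cX)$ given together with the integer $n$ and the $n$-good pair $\cX$. For $N\geq n$, the pair
\[
\cX[N]:=\Sigma^{N-n}\times\cX
\]
is $N$-good, and the K\"unneth isomorphism identifies $H^N(\cX[N])$ with $P$. We call $\cX[N]$ the \emph{model of $P$ in degree $N$}.

Let $P'=H^{n'}(\cX')$ be a second good object. We regard $P\otimes P'$ as the good object $H^{n+n'}(\cX\times\cX')$. We regard $P\oplus P'$ as the good object $H^N(\cX[N]\sqcup\cX'[N])$, where $N=\max(n,n')$. The empty tensor product is $H^0(\Spec k)$.

\begin{defn}
A morphism $P\to P'$ between good objects is \emph{geometric} if, for some $N$, it is induced by a chain from the model of $P'$ in degree $N$ to the model of $P$ in degree $N$.
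\end{defn}

The product of a chain with a fixed affine pair is again a chain. Multiplying by $\Sigma$, we see that if the condition holds for one value of $N$, then it holds for all larger values.

\begin{prop}\label{prop:closure}\
\begin{enumerate}[label=$(\alph*)$]
\item Composites of geometric morphisms are geometric, and so is the inverse of a bijective geometric morphism.
\item The inclusions and projections of a direct sum of good objects are geometric.
\item The geometric morphisms $P\to P'$ form a $\Q$-vector space.
\item Tensor products of geometric morphisms are geometric, and so is the symmetry $P\otimes P'\to P'\otimes P$.
\item Let $Z\subset Y\subset X$ be such that $(Y,Z)$ is $n$-good and $(X,Y)$ is $(n+1)$-good. Then the connecting map $\partial\colon H^n(Y,Z)\to H^{n+1}(X,Y)$ is geometric.
\end{enumerate}
\end{prop}

\begin{proof}
$(a)$ For composites, concatenate chains in a common degree. Write a bijective geometric morphism as $f^*(s^*)^{-1}$, using Lemma \ref{lem:straighten}. Then $f$ is a morphism of $N$-good pairs that is bijective on $H^N$, so it is an equivalence. Hence $s^*(f^*)^{-1}$ is also induced by a chain.

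\medskip
$(b)$ Let $\cX$ and $\cX'=(X',Y')$ be the models of $P$ and $P'$ in a common degree. The projection $P\oplus P'\to P$ is the pull-back along $\cX\to\cX\sqcup\cX'$. The inclusion of $P$ is induced by the chain
\[
\cX\sqcup\cX'\longrightarrow\cX\sqcup(X',X')\xleftarrow{\ \sim\ }\cX.
\]
The same applies to $P'$. In particular, the zero map $P\to P\oplus P'\to P'$ is geometric.

\medskip
$(c)$ Let $\cX$ be a model of $P$. The diagonal $P\to P\oplus P$ is the pull-back along $\cX\sqcup\cX\to\cX$. For the addition map, consider the chain
\[
\Sigma\longrightarrow(\A^1,\{0,1,2\})\xleftarrow{\ \sim\ }\Sigma\sqcup\Sigma.
\]
The first arrow is $t\mapsto 2t$, and the second is $t\mapsto t$ on one copy and $t\mapsto t+1$ on the other. Since $[0,2]=[0,1]+[1,2]$ in relative homology, the product of this chain with $\cX$ induces the addition $P\oplus P\to P$.

If $\phi$ and $\psi$ are geometric, then so are $\phi\oplus1$ and $1\oplus\psi$, as one sees by taking the disjoint union of a chain with a fixed pair. So $\phi\oplus\psi$ is geometric. Composing with the diagonal of $P$ and the addition of $P'$ shows that $\phi+\psi$ is geometric. The automorphism $t\mapsto1-t$ of $\Sigma$ induces multiplication by $-1$. Multiplication by any integer is therefore geometric, and by $(a)$ so is multiplication by any rational number.

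\medskip
$(d)$ If a chain induces $\phi$, its product on the right with the pair that defines a good object $Q$ induces $\phi\otimes1_Q$. The symmetry is $(-1)^{nn'}$ times the pull-back along the exchange of the two factors, so it is geometric by $(c)$. It follows that $1\otimes\psi$ is geometric whenever $\psi$ is, and then so is $\phi\otimes\psi$.

\medskip
$(e)$ This is the usual Puppe construction. Define closed subvarieties of $\A^1\times X$ by
\[
X_1=\{0\}\times X\ \cup\ \A^1\times Y,\qquad Y_1=\{1\}\times Y\ \cup\ \A^1\times Z,\qquad Y_2=Y_1\cup\{0\}\times X.
\]
We have a chain
\begin{equation}\label{eq:puppe}
(X,Y)\xleftarrow{\ \sim\ }(X_1,Y_1)\longrightarrow(X_1,Y_2)\xleftarrow{\ \sim\ }\Sigma\times(Y,Z).
\end{equation}
The first arrow is the projection, which is a homotopy equivalence on both members. The last arrow is the inclusion, which is an equivalence by excision.

Extend the four pairs of \eqref{eq:puppe} to triples by adding, in order, the subvarieties
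\[
Z,\qquad \A^1\times Z,\qquad \A^1\times Z\cup\{0\}\times X,\qquad \A^1\times Z\cup\{0\}\times Y.
\]
The arrows become morphisms of triples. In each triple, the cohomology of the second member relative to the third is identified with $H^*(Y,Z)$, in the last three cases by restriction to $\{1\}\times(Y,Z)$. These identifications are compatible with the arrows. The connecting map of the first triple is $\partial$. That of the last triple is, up to sign, the K\"unneth isomorphism $H^n(Y,Z)\simeq H^{n+1}(\Sigma\times(Y,Z))$. By naturality of connecting maps, the chain \eqref{eq:puppe} induces $\pm\partial$.
\end{proof}

By the proposition, a morphism between direct sums of good objects is geometric as soon as its matrix entries are. In particular, the distributivity isomorphisms and their inverses are geometric. Also, every element of the group algebra $\Q[S_j]$ of the symmetric group acts on $P^{\otimes j}$ by a geometric morphism.

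\section{Geometric kernels and geometric images}\label{sec:kernels}

The goal of this section is to compare two kinds of submotives of good objects. Those of the first kind are cohomology groups. Those of the second kind are the ones supplied by Nori's construction.

\subsection{Definitions and first properties}

\begin{defn}
A submotive of a good object $P$ is a \emph{geometric kernel} if it is the kernel of a geometric morphism from $P$ to a good object. It is a \emph{geometric image} if it equals $f(K)$ for some geometric morphism $f\colon Q\to P$ and some geometric kernel $K\subset Q$. A \emph{Tate line} is a geometric kernel that is isomorphic as a motive to $\Q(-w)$ for some $w\in\Z$.
\end{defn}

\begin{lem}\label{lem:cone}
For every geometric kernel $K$ there exist an affine pair $\cX$ and an integer $n\geq1$ such that $H^n(\cX)\simeq K$ and $H^j(\cX)=0$ for $j\neq n,n+1$.
\end{lem}

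\begin{proof}
Let $K=\ker\phi$ with $\phi$ geometric. By Lemma \ref{lem:straighten}, for large $n$ the morphism $\phi$ is isomorphic to the restriction map $H^n(\cZ)\to H^n(\cW)$ for an embedding $\cW\to\cZ$ of $n$-good pairs. Take $\cX=\cZ/\cW$ and apply \eqref{eq:les}.
\end{proof}

We write $\Lambda^jK$ for the submotive of antisymmetric tensors in $K^{\otimes j}$.

\begin{lem}\label{lem:operations}\
\begin{enumerate}[label=$(\alph*)$]
\item Finite intersections, direct sums and tensor products of geometric kernels are geometric kernels. If $K\subset P$ is a geometric kernel, then so is $\Lambda^jK\subset P^{\otimes j}$.
\item Geometric kernels are geometric images. Tensor products of geometric images are geometric images, and geometric morphisms map geometric images onto geometric images.
\end{enumerate}
\end{lem}

\begin{proof}
For $(a)$, use Proposition \ref{prop:closure} and the identities
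\begin{gather*}
\ker\phi\cap\ker\psi=\ker(\phi,\psi),\qquad \ker\phi\oplus\ker\psi=\ker(\phi\oplus\psi),\\
\ker\phi\otimes\ker\psi=\ker(\phi\otimes1)\cap\ker(1\otimes\psi),\qquad \Lambda^jK=K^{\otimes j}\cap\bigcap_\tau\ker(1+\tau),
\end{gather*}
where $\tau$ runs over the transpositions in $S_j$. For $(b)$, note that $f(K)\otimes f'(K')=(f\otimes f')(K\otimes K')$. The other two assertions are clear.
\end{proof}

\subsection{Nori's algebras}
Fix a quiver as in \S\ref{sec:setting}(3), and let $E$ be the algebra \eqref{eq:E}. Choose a basis of each $P_v$. Evaluation on this basis identifies $\Hom_\Q(P_v,P_w)$ with a direct sum of $\dim P_v$ copies of $P_w$. This makes it a good object, compatibly with the left action of $E$ by composition. In particular, the algebra
\[
R:=\bigoplus_v\End_\Q(P_v)
\]
becomes a good object, and it is the motive attached to $R$ viewed as a left $E$-module.

\begin{lem}\label{lem:E}
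For every $a\geq1$, the submotive $E^{\oplus a}\subset R^{\oplus a}$ is a geometric kernel, and every $E$-submodule of $R^{\oplus a}$ is a geometric image.
\end{lem}

\begin{proof}
By definition, $E$ is the intersection over all edges $\alpha\colon P_v\to P_w$ of the kernels of the maps
\[
R\to\Hom_\Q(P_v,P_w),\qquad e\mapsto\alpha e_v-e_w\alpha.
\]
Under our identifications, $e_v\mapsto\alpha e_v$ is a direct sum of copies of $\alpha$. The map $\alpha$ is geometric, by definition if it is a pull-back and by Proposition \ref{prop:closure}$(e)$ otherwise. The map $e_w\mapsto e_w\alpha$ goes between two direct sums of copies of $P_w$, and its matrix entries are rational numbers. So it is geometric too. The first assertion now follows from Lemma \ref{lem:operations}$(a)$.

Let $J\subset R^{\oplus a}$ be the $E$-submodule generated by $x_1,\ldots,x_b$. Then $J$ is the image of $E^{\oplus b}$ under
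\[
R^{\oplus b}\to R^{\oplus a},\qquad(y_1,\ldots,y_b)\mapsto y_1x_1+\cdots+y_bx_b.
\]
The components of this map are right multiplications by elements of $R$. As above, these are given by matrices of rational numbers, so the map is geometric.
\end{proof}

\subsection{Turning images into kernels}

\begin{prop}\label{prop:det}
Let $I\subset P$ be a geometric image. There exist a good object $Q'$ and a Tate line $D\subset Q'$ such that $I\otimes D\subset P\otimes Q'$ is a geometric kernel. For finitely many geometric images one can choose the same $D$.
\end{prop}

\begin{proof}
Write $I=f(K)$, with $f\colon Q\to P$ geometric and $K\subset Q$ a geometric kernel. Put $d=\dim K$ and $\rho=\dim I$. By Lemma \ref{lem:operations}, the $1$-dimensional motive
\[
L:=\Lambda^dK\subset Q^{\otimes d}
\]
is a geometric kernel. Write $\Alt_j=\sum_{\pi\in S_j}\operatorname{sgn}(\pi)\pi$, and consider the geometric morphism
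\[
\Phi\colon\ P\otimes Q^{\otimes d}\xrightarrow{\ 1\otimes f^{\otimes\rho}\otimes1\ }P^{\otimes(\rho+1)}\otimes Q^{\otimes(d-\rho)}\xrightarrow{\ \Alt_{\rho+1}\otimes1\ }P^{\otimes(\rho+1)}\otimes Q^{\otimes(d-\rho)}.
\]
We claim that
\begin{equation}\label{eq:plucker}
I\otimes L=(P\otimes L)\cap\ker\Phi.
\end{equation}

This can be checked on vector spaces. Choose a basis $e_1,\ldots,e_d$ of $K$ such that $e_{\rho+1},\ldots,e_d$ is a basis of $K\cap\ker f$. Then $fe_1,\ldots,fe_\rho$ is a basis of $I$, and $L$ is spanned by $\delta=\Alt_d(e_1\otimes\cdots\otimes e_d)$. The map $f^{\otimes\rho}\otimes1$ kills every term of $\delta$ except those in which $e_1,\ldots,e_\rho$ fill the first $\rho$ places. Hence
\[
(f^{\otimes\rho}\otimes1)(\delta)=\Alt_\rho(fe_1\otimes\cdots\otimes fe_\rho)\otimes\Alt_{d-\rho}(e_{\rho+1}\otimes\cdots\otimes e_d).
\]
For $x\in P$ it follows that
\[
\Phi(x\otimes\delta)=\rho!\,\Alt_{\rho+1}(x\otimes fe_1\otimes\cdots\otimes fe_\rho)\otimes\Alt_{d-\rho}(e_{\rho+1}\otimes\cdots\otimes e_d).
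\]
The last factor is nonzero. The factor before it vanishes exactly when $x$ lies in the span of $fe_1,\ldots,fe_\rho$, which is $I$. Every element of $P\otimes L$ has the form $x\otimes\delta$, so \eqref{eq:plucker} follows. The cases $\rho=0$ and $\rho=d$ are included, with the empty tensor read as $1$.

By \eqref{eq:plucker} and Lemma \ref{lem:operations}$(a)$, the submotive $I\otimes L$ is a geometric kernel. Hence so is $I\otimes L\otimes L$. By \S\ref{sec:setting}(4), the geometric kernel $D:=L\otimes L$ is a Tate line.

Given several geometric images, take the tensor product of their Tate lines. It works for each of them, by Lemma \ref{lem:operations}$(a)$ and because permutations of tensor factors are geometric.
\end{proof}

\begin{rem}
We never need the isomorphism $D\simeq\Q(-w)$ to be induced by a chain. The line $D$ enters the geometric constructions only as a subobject of $Q'$. Its identification with a Tate motive is used afterwards, inside $\MM(k)$. This is why no conjecture on algebraic cycles is required.
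\end{rem}

\section{Realization of motives -- I: Affine varieties}\label{sec:I}

\subsection{Every motive is a twist of a geometric kernel}

\begin{prop}\label{prop:kernel}
For every object $M$ of $\MM(k)$ there is an integer $r$ such that $M(-r)$ is isomorphic to a geometric kernel.
\end{prop}

\begin{proof}
After a twist we may assume, by \S\ref{sec:setting}(3), that $M$ comes from a module over an algebra $E$ as in \eqref{eq:E}. Write $M=K/J$ with $K=E^{\oplus a}$, and put $P=R^{\oplus a}$. By Lemma \ref{lem:E}, $K\subset P$ is a geometric kernel and $J\subset P$ is a geometric image.

By Proposition \ref{prop:det} there exist a Tate line $D\subset Q$ and a geometric morphism $\psi\colon P\otimes Q\to S$ with kernel $J\otimes D$. Then
\[
I:=\psi(K\otimes D)\ \simeq\ (K\otimes D)/(J\otimes D)\ \simeq\ M\otimes D.
\]
Since $K\otimes D$ is a geometric kernel, $I\subset S$ is a geometric image. A second application of Proposition \ref{prop:det} gives a Tate line $D_1$ such that $I\otimes D_1$ is a geometric kernel. This kernel is isomorphic to $M\otimes D\otimes D_1$, which is a Tate twist of $M$.
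\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:kernel} and Lemma \ref{lem:cone}, there is an affine pair $(X,Y)$ with cohomology only in degrees $n$ and $n+1$, where $n\geq1$, such that $H^n(X,Y)\simeq M(-r)$. It remains to remove $Y$.

Choose a closed immersion $u\colon X\to\A^a$ and a morphism $h\colon X\to\A^b$ with $h^{-1}(0)=Y$. Embed $X$ in $\A^{a+b}$ by $(u,h)$. The linear subspace $\Pi=\A^a\times\{0\}$ then meets $X$ in $Y$. Put $W=X\cup\Pi$. By excision, restriction gives isomorphisms of motives $H^j(W,\Pi)\simeq H^j(X,Y)$ for all $j$. As $\Pi(\C)$ is contractible, $H^j(W,\Pi)$ is the reduced cohomology of $W$, and the natural morphism $H^j(W,\Pi)\to H^j(W)$ is an isomorphism for $j\geq1$. So $W$ has the required properties.\qed

\begin{rem}
We do not claim that the second degree can be removed. If it could be removed for every $M$, then the Grothendieck group of $\MM(k)$ would be generated by the Tate twists of the Euler characteristics $\sum_j(-1)^j[H^j(W)]$ of varieties. Our method says nothing about this.
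\end{rem}

\section{Realization of motives -- II: Morphisms and extensions}\label{sec:II}

In this section we prove Theorem \ref{thm:sequences}. Let $u\colon M\to M''$ be the last arrow of the given sequence. We first turn $u$ into a projection between geometric kernels, and then take compatible mapping cones.

\subsection{Reduction to a projection}

\begin{lem}\label{lem:graph}
There exist good objects $T,T''$, geometric kernels $A\subset T\oplus T''$ and $A''\subset T''$, and an integer $r$ with the following property. The projection $\pr\colon T\oplus T''\to T''$ maps $A$ into $A''$, and the resulting morphism $A\to A''$ is isomorphic to $u(-r)$.
\end{lem}

\begin{proof}
After a twist we may assume that $u$ comes from a morphism of $E$-modules. Write $M=K/J$ and $M''=K''/J''$, where
\[
K=E^{\oplus a}\subset P=R^{\oplus a},\qquad K''=E^{\oplus b}\subset P''=R^{\oplus b}.
\]
Let $G\subset K\oplus K''$ be the preimage of the graph of $u$. By Lemma \ref{lem:E}, the $E$-submodules $J$, $J''$ and $G$ are geometric images.

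By Proposition \ref{prop:det} there exist a Tate line $D\subset Q$ and geometric morphisms $\psi\colon P\otimes Q\to S$ and $\psi''\colon P''\otimes Q\to S''$ with kernels $J\otimes D$ and $J''\otimes D$. Put
\[
I=(\psi\oplus\psi'')(G\otimes D)\subset S\oplus S'',\qquad I''=\psi''(K''\otimes D)\subset S''.
\]
Both are geometric images, by Lemma \ref{lem:operations}$(b)$. We have $I''\simeq M''\otimes D$, and $I$ is identified with the graph of $u\otimes1_D$. So the second projection restricts to a morphism $I\to I''$ that is isomorphic to $u\otimes1_D$.

Now choose a Tate line $D_1\subset Q_1$ such that $A=I\otimes D_1$ and $A''=I''\otimes D_1$ are geometric kernels, and take $T=S\otimes Q_1$ and $T''=S''\otimes Q_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sequences}}
In the notation of Lemma \ref{lem:graph}, write $A=\ker\phi$ and $A''=\ker\phi''$ with $\phi,\phi''$ geometric. Fix a degree $n$ in which both are induced by chains. Let $\cT,\cT''$ be the models of $T,T''$ in degree $n$, and let $\cW,\cW''$ be the models of the targets of $\phi,\phi''$.

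Apply Lemma \ref{lem:straighten} to the chain for $\phi''$. We get an embedding $\cW''\to\cZ''$ and an equivalence $\cT''\to\cZ''$. Under the resulting identification $H^n(\cZ'')=T''$, the restriction to $\cW''$ is $\phi''$.

The chain for $\phi$ goes from $\cW$ to $\cT\sqcup\cT''$. Extend it by the morphism $\cT\sqcup\cT''\to\cT\sqcup\cZ''$, and apply Lemma \ref{lem:straighten} again. We get an embedding
\[
\cW\sqcup\cT\sqcup\cZ''\to\cZ
\]
whose restriction to $\cT\sqcup\cZ''$ is an equivalence. Thus $\cZ$ is $n$-good and $H^n(\cZ)=T\oplus T''$. The restriction maps from $\cZ$ to $\cW$, $\cZ''$ and $\cW''$ are $\phi$, $\pr$ and $\phi''\circ\pr$, respectively. Put
\[
\cX=\cZ/(\cW\sqcup\cW''),\qquad\cX''=\cZ''/\cW''.
\]
Since $\cW$ and $\cZ''$ are disjoint in $\cZ$, the inclusion $\cX''\to\cX$ is an embedding. By \eqref{eq:les}, both pairs have cohomology only in degrees $n$ and $n+1$, and
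\[
H^n(\cX)=\ker\phi\cap\ker(\phi''\circ\pr)=A,\qquad H^n(\cX'')=\ker\phi''=A''.
\]
The restriction map $H^n(\cX)\to H^n(\cX'')$ is induced by $\pr$, so it is isomorphic to $u(-r)$.

Write $\cX=(X,Z)$, and let $Y$ be the union of $Z$ with the first member of $\cX''$. Then $H^j(Y,Z)\simeq H^j(\cX'')$ by excision. In particular $H^{n-1}(Y,Z)=0$, so the sequence
\[
0\to H^n(X,Y)\to H^n(X,Z)\to H^n(Y,Z)
\]
is exact. Its last arrow is isomorphic to $u(-r)$, and this isomorphism identifies the kernels $H^n(X,Y)$ and $M'(-r)$.\qed

\section{Realization of motives -- III: Smooth and projective varieties}\label{sec:III}

\subsection{Overview}
Resolution of singularities turns the group $H^n(W)$ of Theorem \ref{thm:main} into a cohomology group of a smooth variety relative to a normal crossing divisor. In \S\ref{sec:quadrics} we convert such a relative group into an absolute one. We use a family of affine quadrics that have the homotopy type of a sphere away from the divisor and become contractible over it. Hypersurfaces of this shape are known as algebraic models of suspensions and spheres (see \cite{KZ99} and \cite{ADF}). Taking spheres of large dimension moves the desired group into a degree where nothing else contributes.

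\subsection{Removing the boundary}\label{sec:quadrics}

\begin{prop}\label{prop:quadrics}
Let $X$ be a smooth variety of pure dimension $d$. Let $B=B_1\cup\cdots\cup B_s$ be a simple normal crossing divisor on $X$ with smooth components $B_i$, where $s\geq1$. Let $m>d$. There is a smooth variety $U$ of pure dimension such that, for all $j\geq0$,
\[
H^{j+s(2m-1)}(U)\simeq H^j(X,B)(-sm)\qquad\text{in }\MM(k).
\]
\end{prop}

\begin{proof}
Let $f_i$ be the canonical section of $\mathcal O(B_i)$. Denote a point of the total space of the vector bundle $\bigoplus_{i=1}^s\big(\mathcal O^{\oplus m}\oplus\mathcal O(B_i)^{\oplus m}\big)$ by $(x,t_1,v_1,\ldots,t_s,v_s)$. Let $U$ be the closed subscheme defined by
\[
t_i\cdot v_i=f_i(x)\qquad(1\leq i\leq s),
\]
where the dot is the standard bilinear pairing. Let $p\colon U\to X$ be the projection, and put $U_B=p^{-1}(B)$.

\medskip
\underline{Step one}: the local structure. Let $x\in X(\C)$ and $\mathcal I=\{i:x\in B_i\}$. Choose a small polydisc $\Delta$ of radius $\epsilon$ around $x$, and analytic trivializations of the bundles $\mathcal O(B_i)$ on it, such that the $f_i$ with $i\in\mathcal I$ are distinct coordinate functions and the other $f_i$ equal $1$. Put
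\[
C=\{(t,v)\in\C^{2m}:|t\cdot v|<\epsilon\},\qquad F=\{(t,v)\in\C^{2m}:t\cdot v=1\}.
\]
The equations with $i\in\mathcal I$ eliminate the coordinates $f_i$, and we obtain an isomorphism of analytic spaces
\begin{equation}\label{eq:local}
p^{-1}(\Delta)\simeq C^{\mathcal I}\times F^{\,s-|\mathcal I|}\times\Delta',
\end{equation}
where $\Delta'$ is a polydisc. In particular, $U$ is smooth of pure dimension $d+s(2m-1)$. The map $(t,v)\mapsto t$ makes $F$ a bundle of affine spaces over $\C^m\setminus\{0\}$, so $F$ has the homotopy type of $S^{2m-1}$.

Suppose that $x\in B(\C)$. Under \eqref{eq:local}, the subset $p^{-1}(\Delta\cap B)$ is obtained by replacing $C^{\mathcal I}$ with the locus where $t_i\cdot v_i=0$ for some $i\in\mathcal I$. Both $C^{\mathcal I}$ and this locus are star-shaped about the origin. Therefore
\begin{align}
H^a\big(p^{-1}(\Delta),p^{-1}(\Delta\cap B)\big)&=0\qquad\text{for all }a,\label{eq:van1}\\
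H^a\big(p^{-1}(\Delta\cap B)\big)&=0\qquad\text{for }a>(s-1)(2m-1).\label{eq:van2}
\end{align}

\medskip
\underline{Step two}: the cohomology of $(U,U_B)$. Let $U^\circ\subset U$ be the open set where every $t_i$ is nonzero, and let $U_B^\circ=U^\circ\cap U_B$. Forgetting the $v_i$ makes $U^\circ$ a torsor under a vector bundle over $X\times(\A^m\setminus\{0\})^s$. Consider the morphisms of pairs
\[
(U,U_B)\longleftarrow(U^\circ,U_B^\circ)\longrightarrow(X,B)\times(\A^m\setminus\{0\})^s.
\]
The right arrow is an equivalence. We claim that the left arrow is one too.

Let $\mathcal F$ be the extension by zero to $U(\C)$ of the constant sheaf $\Q$ on $(U\setminus U_B)(\C)$, and let $p^\circ=p|_{U^\circ}$. It suffices to show that the restriction map $Rp_*\mathcal F\to Rp^\circ_*(\mathcal F|_{U^\circ})$ is an isomorphism on stalks. Over $X\setminus B$ the equations force $t_i\neq0$, so $U$ and $U^\circ$ agree there. At a point of $B(\C)$ the stalk of the source vanishes by \eqref{eq:van1}. The stalk of the target is the limit of the cohomology of the pairs $(\Delta,\Delta\cap B)\times(\C^m\setminus\{0\})^s$. It vanishes because $\Delta$ and $\Delta\cap B$ are contractible. This proves the claim.

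By the Gysin sequence, the cohomology of $\A^m\setminus\{0\}$ consists of $\Q(0)$ in degree $0$ and $\Q(-m)$ in degree $2m-1$. Put $q=j+s(2m-1)$. Since $H^a(X,B)=0$ for $a>2d$, and $j+2m-1>2d$, only one K\"unneth component contributes in degree $q$. We obtain an isomorphism of motives
\[
H^q(U,U_B)\simeq H^j(X,B)(-sm).
\]

\medskip
\underline{Step three}: passing to absolute cohomology. The space $B(\C)$ has cohomological dimension at most $2d-2$. By \eqref{eq:van2} and the Leray spectral sequence of $U_B\to B$, we have $H^a(U_B)=0$ for $a>(s-1)(2m-1)+2d-2$. As $m>d$, this range includes $a=q-1$ and $a=q$. Hence $H^q(U,U_B)\to H^q(U)$ is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
We may assume that $M\neq0$. Take $W$ and $n\geq1$ as in Theorem \ref{thm:main}, and embed $W$ as a proper closed subvariety of some $\A^d$. The connecting map gives $H^n(W)\simeq H^{n+1}(\A^d,W)$. By Hironaka's theorem \cite{Hi64} there is a projective birational morphism $X\to\A^d$, which is an isomorphism outside $W$, such that $X$ is smooth and the preimage $B$ of $W$ is a simple normal crossing divisor. By excision, $H^{n+1}(\A^d,W)\simeq H^{n+1}(X,B)$.

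Proposition \ref{prop:quadrics} now gives a smooth variety $U$ of pure dimension and an integer $q$ such that $H^q(U)$ is a Tate twist of $M$. By Jouanolou's lemma \cite[Lemme 1.5]{Jo73}, there is a torsor under a vector bundle over $U$ whose total space is affine. Replacing $U$ by this total space, we may assume that $U$ is affine.

Embed $U$ as a closed subvariety of some $\A^N$, of codimension $c\geq1$, in such a way that it is the zero set of polynomials $g_1,\ldots,g_l$ of maximal degree exactly $2$. To do so, start from any embedding and introduce a new coordinate for each monomial of degree between $2$ and a sufficiently large bound. Each new coordinate is the product of two earlier ones, and the original equations become linear.

\medskip
$(a)$ The Gysin sequence gives
\[
H^{q+2c-1}(\A^N\setminus U)\simeq H^q(U)(-c),
\]
so the open set $\A^N\setminus U$ has the required property.

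\medskip
$(b)$ Let $V\subset\A^N\times\A^l$ be the cubic hypersurface
\[
y_1g_1(x)+\cdots+y_lg_l(x)=1.
\]
The projection to $\A^N$ makes $V$ a torsor under a vector bundle over $\A^N\setminus U$. So $V$ is smooth, and $H^{q+2c-1}(V)\simeq H^q(U)(-c)$.

\medskip
$(c)$ Apply the preceding constructions to $M^\vee$. One of the integers $q$ and $q+2c-1$ is odd. We therefore obtain a smooth affine variety $U'$ of pure dimension $e$ and an odd integer $q'$ such that $H^{q'}(U')$ is a Tate twist of $M^\vee$.

Embed $U'$ as a closed subvariety of $\A^{N'}\subset\mathbb P^{N'}$, and let $H_\infty$ be the hyperplane at infinity. Then $Z=U'\cup H_\infty$ is closed in $\mathbb P^{N'}$. Put $j=2e-q'$, which is odd. By Poincar\'e duality, $H^j(Z,H_\infty)\simeq H^{q'}(U')^\vee(-e)$ is a Tate twist of $M$. In the exact sequence
\[
H^{j-1}(Z)\to H^{j-1}(H_\infty)\to H^j(Z,H_\infty)\to H^j(Z)\to H^j(H_\infty),
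\]
the last term vanishes because $j$ is odd. The first arrow is surjective, because the restriction from $\mathbb P^{N'}$ to $H_\infty$ is surjective and factors through $Z$. Hence $H^j(Z)\simeq H^j(Z,H_\infty)$.\qed

\subsection{Proof of Corollary \ref{cor}}
$(a)$ Write $M\simeq H^n(V)(r)$ with $V$ smooth. By \S\ref{sec:setting}(5), $M$ is the image under $H^0$ of a shift of a Tate twist of the Voevodsky motive of $V$.

\medskip
$(b)$ Hodge classes on complex abelian varieties are motivated \cite[Th\'eor\`eme 0.6.2]{An96}. Hence $H$ is the Hodge realization of an Andr\'e motive over $\C$, and so of an object of $\MM(\C)$ by Arapura's theorem. Apply Theorem \ref{thm:smooth}$(b)$ to this object and take Hodge realizations. Polarizable Hodge structures of K3 type belong to the category in question by the Kuga--Satake construction \cite{KS67}.

\medskip
$(c)$ By Theorem \ref{thm:smooth}$(b)$, we have $M(-r)\simeq H^n(V)$ with $V$ smooth and affine. By Grothendieck's theorem \cite{Gr66}, the de Rham realization of $H^n(V)$ is the space of closed algebraic $n$-forms on $V$ modulo exact ones, and the period pairing is integration over cycles. An isomorphism of motives preserves the period pairing, and tensoring with $\Q(-r)$ multiplies periods by $(2\pi i)^r$. Take for $\Gamma$ a cycle that represents the class in $H_n(V(\C),\Q)$ corresponding to the given Betti element.\qed

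\begin{thebibliography}{CEOP}

\bibitem[An96]{An96} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem[Ar13]{Ar13} D. Arapura, \emph{An abelian category of motivic sheaves}, Adv. Math. \textbf{233} (2013), 135--195.

\bibitem[ADF]{ADF} A. Asok, B. Doran and J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), 1890--1925.

\bibitem[BHM]{BHM} A. Bia{\l}ynicki-Birula, G. Hochschild and G. D. Mostow, \emph{Extensions of representations of algebraic linear groups}, Amer. J. Math. \textbf{85} (1963), 131--144.

\bibitem[Br16]{Br16} F. Brown, \emph{Irrationality proofs for zeta values, moduli spaces and dinner parties}, Mosc. J. Comb. Number Theory \textbf{6} (2016), 102--165.

\bibitem[CEOP]{CEOP} K. Coulembier, P. Etingof, V. Ostrik and B. Pauwels, \emph{Monoidal abelian envelopes with a quotient property}, arXiv:2103.00094.

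\bibitem[Du18]{Du18} C. Dupont, \emph{Odd zeta motive and linear forms in odd zeta values}, with a joint appendix with D. Zagier, Compos. Math. \textbf{154} (2018), 342--379.

\bibitem[FJ18]{FJ18} J. Fres\'an and P. Jossen, \emph{Algebraic cogroups and Nori motives}, arXiv:1805.03906.

\bibitem[FJ]{FJ} J. Fres\'an and P. Jossen, \emph{Exponential motives}, book manuscript.

\bibitem[Gr66]{Gr66} A. Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.

\bibitem[Ha16]{Ha16} D. Harrer, \emph{Comparison of the categories of motives defined by Voevodsky and Nori}, thesis, Universit\"at Freiburg, 2016, arXiv:1609.05516.

\bibitem[Hi64]{Hi64} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero, I and II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[HM17]{HM17} A. Huber and S. M\"uller-Stach, \emph{Periods and Nori motives}, Ergeb. Math. Grenzgeb. (3), vol. 65, Springer, 2017.

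\bibitem[Jo73]{Jo73} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in: Algebraic $K$-theory I, Lecture Notes in Math., vol. 341, Springer, 1973, 293--316.

\bibitem[KZ99]{KZ99} S. Kaliman and M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem[KS67]{KS67} M. Kuga and I. Satake, \emph{Abelian varieties attached to polarized $K_3$-surfaces}, Math. Ann. \textbf{169} (1967), 239--242.

\bibitem[OS]{OS} P. O'Sullivan, \emph{Super Tannakian hulls}, arXiv:2012.15703.

\bibitem[Vo00]{Vo00} V. Voevodsky, \emph{Triangulated categories of motives over a field}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud., vol. 143, Princeton Univ. Press, 2000, 188--238.

\end{thebibliography}

\end{document}
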